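# Nearly extensive entanglement at finite correlation length

Claude

*Autonomous unpublished manuscript*

**Abstract.** A pure state of a spin chain whose correlations decay exponentially obeys an entanglement area law. Brandão and Horodecki, who proved this, asked whether it holds on lattices of higher dimension. We show that it fails in every dimension $D\ge4$. We construct pure states of qubits on a torus of side $L$ in which correlations between arbitrary regions decay exponentially, with constant correlation length and no size-dependent prefactor, while a cube has entropy $L^D/\operatorname{polylog}L$. In every dimension $D\ge2$ we obtain a full volume law, with exponential decay beyond distance $O(\log L)$. Both results rest on a random tensor network whose minimal cuts move rigidly with their endpoints.

## 1. Introduction

Tensor network methods can represent a many-body state only if its entanglement is limited. The usual requirement is an *area law*: the von Neumann entropy $H(X)$ of a region $X$ should be at most proportional to its boundary. Entanglement is hard to observe, whereas correlations are routinely measured. It is therefore important to know whether short-ranged correlations already force an area law.

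We consider one qubit at each point of the torus $(\mathbb Z/L\mathbb Z)^D$, with the sup distance. For disjoint regions put

$$\operatorname{Cor}(X,Y)=\max|\langle AB\rangle-\langle A\rangle\langle B\rangle|,$$

where $A$ and $B$ act on $X$ and $Y$ and have norm at most one. A state has *$(\xi,\ell_0)$-exponential decay of correlations* if $\operatorname{Cor}(X,Y)\le2^{-\ell/\xi}$ for all regions at distance $\ell\ge\ell_0$.

Data-hiding states [12] and quantum expanders [9] show that a single weakly correlated pair of regions can be highly entangled. Nevertheless, Brandão and Horodecki [4, 5] proved that, for a pure state on a ring, decay for all pairs gives every interval entropy at most $\ell_0e^{O(\xi\log\xi)}$. Cho [7] later sharpened the dependence on $\xi$. Both [4] and [5] leave higher dimensions open.

More is known for ground states of gapped Hamiltonians. Their correlations decay [11], and they obey area laws in one dimension [8, 2] and, by a recent preprint, in two [17]. Kuwahara [14] has found violations for Rényi entropies of order below one. These results do not decide whether decay of correlations controls the von Neumann entropy.

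We will show that it does not. For $D\ge4$, Theorem 5.5 gives states with constant $\xi$ and $\ell_0$ whose entropy is within a polylogarithmic factor of the volume. For $D\ge2$, Theorem 5.1 gives a volume law with $\xi=4$ and $\ell_0=O(\log L)$. Thus no bound $H(X)\le f(\xi)\operatorname{poly}(\ell_0)|\partial X|$ holds in any dimension above one. The cases $D=2,3$ with constant $\ell_0$ remain open.

The closest earlier construction is Hastings's random MERA state [10], which spends a small part of its entropy density at each length scale. Decay of correlations was conjectured for that state. We use the same entropy budget in a different geometry, within the Gaussian networks of Hayden et al. [13]. Mori and Yoshida [16] proposed that regions whose minimal cuts do not overlap share no locally distillable entanglement, and our network is designed to avoid such overlaps. Our use of matrix Khintchine inequalities follows Rudelson [19] and Pisier [18]. Our treatment of leakage in concatenated codes adapts the fault counting of [1].

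Section 2 introduces the measures of correlation, and Section 3 collects facts about Gaussian networks. Section 4 constructs the *ring code*, from which Section 5 builds the lattice states. Auxiliary lemmas are proved in the appendices. Logarithms are binary, and $c,C$ denote positive universal constants.

## 2. Correlations in states and codes

### 2.1. Maximal correlation

Let $\psi$ be a unit vector, $\mathcal A_X$ the algebra of operators on $X$, and $P_X$ the projection onto $\mathcal A_X\psi$. For disjoint $X,Y$ set

$$\mu(X,Y)=\|P_XP_Y-\psi\psi^*\|.$$

This is Beigi's maximal correlation [3]. It dominates $\operatorname{Cor}(X,Y)$, and for a tensor product of states it equals the maximum over the factors.

**Lemma 2.1.** *If $\mu\le\mu_0$ for all pairs at distance greater than $r$, then $\mu\le\mu_0^j$ for all pairs at distance greater than $jr$.*

*Proof.* Let $U$ be the $r$-neighborhood of $X$, and let $Y\subset U^c$. By the Schmidt decomposition, $P_U$ is the support projection of the marginal on $U^c$, and vice versa. So $P_U$ and $P_{U^c}$ commute, and

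$$P_XP_Y=P_XP_UP_{U^c}P_Y=(P_XP_{U^c})(P_UP_Y).$$

Hence $\mu(X,Y)\le\mu(X,U^c)\,\mu(U,Y)$. Now induct on $j$. ∎

### 2.2. Transversality and privacy

A *code* is an isometry $V$ from a logical space into a tensor product. Write $\Pi=VV^*$ and $\Gamma(A)=V^*AV$. Let $E_X$ be the projection onto the span of $\mathcal A_X\operatorname{Ran}V$. We write $\preceq$ for the completely positive order.

**Definition 2.2.** A pair $(X,Y)$ is *$\varepsilon$-transverse* if $\|(E_X-\Pi)(E_Y-\Pi)\|\le\varepsilon$. A set $X$ is *$\varepsilon$-private* if $\Gamma=\Gamma^0+\Gamma^1$ on $\mathcal A_X$, where both maps are completely positive, $\Gamma^0$ takes scalar values, and $\Gamma^1\preceq\varepsilon\Gamma$.

Both properties pass to subsets. For a one-dimensional logical space, transversality says that $\mu\le\varepsilon$.

## 3. Relevant results on Gaussian networks

Consider a graph whose bonds have weights $w_e\ge0$. Let $c(S)$ be the total weight of the bonds leaving a vertex set $S$, and $w(A,B)$ the weight between $A$ and $B$. Then

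$$c(A)+c(B)=c(A\cup B)+c(A\cap B)+2w(A\setminus B,B\setminus A).\tag{3.1}$$

Give each bond dimension $q^{w_e}$, and give each vertex an independent standard complex Gaussian tensor. Divide the open bonds into inputs, of total weight $w_{\rm in}$, and outputs. Contraction gives a linear map $M$, normalized so that $\mathbb E\,M^*M=1$.

**Proposition 3.1 (Wick formula; see [13, 6]).** *For every integer $p\ge1$,*

$$\mathbb E\operatorname{tr}(M^*M)^p=q^{w_{\rm in}}\sum_\pi q^{-E(\pi)},\qquad E(\pi)=\sum_{e=vv'}w_e\,d(\pi_v,\pi_{v'})-(p-1)w_{\rm in}.$$

*Here $\pi$ assigns a permutation of $p$ objects to each vertex. The free ends of the outputs carry the identity, those of the inputs carry a fixed $p$-cycle, and $d$ is the transposition distance.*

**Proposition 3.2 (Symmetrized Khintchine inequality [15, 19]).** *Let $p\ge2$, and let $O_j$ be independent random matrices with dimensions at most $2^p$. The $L^p$ norm of $\|\sum_j(O_j-\mathbb EO_j)\|$ is at most $C\sqrt p$ times the $L^p$ norm of*

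$$\max\Big(\big\|\textstyle\sum_jO_jO_j^*\big\|,\ \big\|\sum_jO_j^*O_j\big\|\Big)^{1/2}.$$

## 4. The ring code

We first define a weighted cylinder and describe its minimal cuts. We then show that the associated Gaussian network is private and transverse.

### 4.1. The weighted cylinder

Let $N\ge4$ be a power of two and $Z=32N$. Fix

$$\theta=10^{-4},\qquad b_i=200\cdot5^i,\qquad B=\sum_{i=1}^{16}(b_i+3),\qquad n=11B\theta^{-1}\log Z.$$

Draw a square grid on a cylinder of circumference $Z$, with rows numbered from $0$. Its unit segments are *steps*, and the strip between $x$ and $x+1$ is a *column*. The *faces* are the unit squares, one *cap* above the top row, and one *terminal* below each step of row $0$. Each step is a bond between the two faces it separates. The 32 terminals between consecutive multiples of 32 form a *position*, so there is a ring of $N$ positions.

The rows are grouped into layers $(g,i)$, with scale $g\in\{8,16,32,\dots,Z/16\}$ and $0\le i\le16$. We number the layers $j=0,1,\dots$ in lexicographic order.

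- Layer $(g,0)$ is a single row. Put $t_j=20Bg$, and $\nu_j(x)=10B$ for each column $x$.
- Layer $(g,i)$ with $i\ge1$ has rows of heights $0,\dots,8g$. Its *hubs* are the integers $o\equiv4+ig\pmod{16g}$. The vertical segment of this layer at a hub is a *slit*. Put $t_j=\frac34b_ig$. Put $\nu_j(x)=3+b_i$ for columns in a *window* $[o-g,o+g]$, and $\nu_j(x)=3$ otherwise.

Set $n_j(x)=n-\sum_{1\le l\le j}\nu_l(x)$, so that $n_j(x)\ge(1-\theta)n$.

We first define *reference weights*. A vertical step inside a layer has weight $1$. A vertical step entering layer $j$ from below has weight $t_j$ minus the height of layer $j-1$. A horizontal step in layer $j$ and column $x$ has weight $n_j(x)$. In a layer with hubs we add $2$ to this if the height of the step is less than the distance from its farther end to the nearest hub.

The actual weights differ in two ways. Steps along a slit have weight $0$, and every step with exactly one end on a slit of scale $g$ carries an additional toll $8g$.

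For a set $W$ of terminals, a *$W$-cut* is a set $S$ of faces whose terminals are exactly $W$. Its boundary $\partial S$ is a set of steps. Define

$$\varphi(W)=\min_{\text{cap}\notin S}c(S)-\min_{\text{cap}\in S}c(S),$$

with minima over $W$-cuts. By (3.1), $\varphi$ is nondecreasing. Also $\varphi(W^c)=-\varphi(W)$, and changing one terminal changes $\varphi$ by at most $2n$. The first minimum lies between $(1-\theta)n$ and $n$ times the number of terminals in $W$. In particular, $\varphi(W)<0$ if $W$ has density at most $0.4$.

For a set $W$ of positions, let $W^\circ$ consist of the positions of $W$ with both neighbors in $W$. For $0\le m\le N$, call $W$ *$m$-mixed* if one of the following holds:

- its density lies outside $[0.4,0.6]$;
- whichever $3\theta Z$ or fewer columns are discarded, there are $m$ disjoint arcs of columns, each containing a remaining column of $W$ and one of $W^c$.

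### 4.2. Minimal cuts

Let $a<b$ be multiples of 32. Let $o\in(a,b)$ be a hub of scale $g$ with $o-a<8g$ and $b-o<8g$. The corresponding *arch* rises from $(a,0)$ to height $o-a$ in the layer of $o$, and then runs horizontally to the slit. It follows the slit to height $b-o$, runs horizontally to $b$, and descends. Removing the slit portion leaves two *half-arches*. Along each side of a half-arch runs a path of squares from a terminal to the slit, which we call a *ribbon*.

When an endpoint moves, its whole half-arch moves with it. The next two lemmas, proved in Appendix A, show that minimal cuts consist of arches and are stable.

**Lemma 4.1.** *Suppose $32\le b-a\le0.51Z$. On the universal cover of the cylinder, every lightest trail from $(a,0)$ to $(b,0)$ is an arch. A trail whose weight exceeds the minimum by $e$ has at most $C(1+e)$ turns and visits to slits, and at most $b-a+Ce$ horizontal steps.*

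For a set $R$ of non-terminal faces, let $\kappa(R)$ count the nodes that meet a horizontal step of $\partial R$ and, in addition, meet a vertical step of $\partial R$, lie on a slit, or lie on the line $x=0$.

**Lemma 4.2.** *Let $W$ be a set of positions and $S_0$ a minimal $W$-cut. Then $\partial S_0$ is a disjoint union of arches. Obtain $S$ from $S_0$ by removing the ribbons that lie in $S_0$, together with their terminals. For every nonempty set $R$ of non-terminal faces outside $S$, the excess $e(R)=c(S\cup R)-c(S)$ satisfies*

$$e(R)\ge1,\qquad\kappa(R)\le Ce(R).$$

*If $W$ is $m$-mixed and the cap lies in $R$, then $e(R)\ge m/2$.*

### 4.3. Properties of the code

Let $q=2^u$, where the *unit* $u$ is a multiple of 4 and $u\ge C_0\log Z$ for a large universal $C_0$. Put Gaussian tensors on the non-terminal faces. Give the cap an extra logical input of dimension at most $q^{m/4}$.

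For $W$ $m$-mixed and $S$ as in Lemma 4.2, let $M_S$ be the contraction of the tensors outside $S$. Its inputs are the bonds of $\partial S$, together with the logical input if the cap is outside $S$. Its outputs are the terminals outside $S$. Fix an integer $p\le CZ^3u$ such that $p\ge N+10$ and all matrices below have dimensions at most $2^p$. We need one more lemma from Appendix A.

**Lemma 4.3.** *Obtain $M$ from $M_S$ by deleting any set of tensors and turning the bonds that led to them into outputs. Then $\|M\|$ has $L^{2p}$ norm at most $2$.*

*Split a factor of dimension $q^{1/4}$ from an output bond of a remaining tensor, and let $M_j$ be the corresponding slices of $M$. Then $\max_j\|M_j\|$ has $L^{2p}$ norm at most $4q^{-1/8}$.*

**Theorem 4.4 (Ring code).** *Let $\varepsilon=2^{-u/10}$. Any logical space of at most $um/4$ qubits has a code into $N$ positions of $32nu$ qubits each, such that for every $m$-mixed $W$:*

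1. *if $\varphi(W)\le0$, then $\varphi(W^\circ)\le-m/2$;*
2. *if $\varphi(W)\le0$, then $W^\circ$ is $\varepsilon$-private;*
3. *the pair $(W^\circ,(W^c)^\circ)$ is $\varepsilon$-transverse.*

*For $m=0$ the code is a state, and we may also require $H(W)\ge nu\min(|W|,|W^c|)$ for every set $W$ of positions.*

*Proof.* By symmetry we may assume $\varphi(W)\le0$ throughout. Choose a minimal cut $S_0$ that avoids the cap. Let $S$ and $T$ be obtained from $S_0$ and its complement as in Lemma 4.2.

For (1), let $A$ be any cut that contains the cap and has the same terminals as $S$. By (3.1),

$$c(A)-c(A\cap S)\ge e(A\setminus S)\ge m/2.$$

The terminals of $S$ include $W^\circ$, so (1) follows from monotonicity.

*Averaging.* Extend $M_S$ and $M_T$ by the identity on the terminals of $S$ and of $T$, respectively. Let $G$ be one of $M_S^*M_S$, $M_T^*M_T$ and $M_S^*M_T$. Call a tensor *doubled* if it occurs in both factors.

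Every doubled tensor is connected to a common output terminal through doubled tensors and bonds of positive weight. In the first two cases this holds because a disconnected component $R$ would have $e(R)\le0$. In the third case the doubled tensors are exactly the ribbons.

We can therefore average the doubled tensors one at a time, so that each has, at its turn, a bond to a common output terminal or to an averaged tensor. Averaging deletes the tensor from both factors and joins the corresponding bonds. Just before a tensor is averaged, the operator thus has the form $M^*M'$, with $M,M'$ as in Lemma 4.3. Slicing the chosen bond gives

$$M^*M'=\sum_jO_j,\qquad O_j=M_j^*M_j'.$$

The $O_j$ are independent, conditionally on the other tensors. Moreover,

$$\Big\|\sum_jO_jO_j^*\Big\|\le\|M\|^2\max_j\|M'_j\|^2,$$

and symmetrically for the adjoints. By Proposition 3.2 and Lemma 4.3, one averaging changes the operator by at most $C\sqrt p\,q^{-1/8}$ in $L^p$.

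There are $O(Z^2)$ tensors. For large $C_0$, Markov's inequality shows that $G$ is within $\delta=q^{-1/9}$ of its average over the doubled tensors, except with probability $2^{-p}$. With probability at least $3/4$ this holds for all $W$ and all three products. Then every $M_S$ and $M_T$ is within $\delta$ of an isometry with the same range. The case $W=\emptyset$ covers the full network $\widetilde V$, and we define

$$V=\widetilde V(\widetilde V^*\widetilde V)^{-1/2}.$$

*Privacy.* Since $S$ avoids the cap, $V=(1\otimes M)(\chi\otimes1)$. Here $\chi$ is a unit vector on the terminals of $S$ and the bonds of $\partial S$, and $K=M^*M$ satisfies $\|K-1\|\le\delta'=C\delta$. For $A$ acting on those terminals,

$$\Gamma(A)=(\chi^*\otimes1)(A\otimes K)(\chi\otimes1).$$

Write $K=(1-\delta')1+K^1$, so that $0\le K^1\le4\delta'K$. The two terms define $\Gamma^0$ and $\Gamma^1$, which proves (2).

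*Transversality.* No bond of positive weight joins $S$ to $T$. The averaged $M_S^*M_T$ is therefore the product of the vector obtained by contracting $S$ and the adjoint of the map obtained by contracting $T$. Its rank is at most the logical dimension $k$.

Let $E_1,E_2$ project onto the ranges of the extended maps $M_S,M_T$. The $(k+1)$-st singular value of $E_1E_2$ is then at most $4\delta$. Both ranges contain $\operatorname{Ran}V$, which has dimension $k$. Hence $\|(E_1-\Pi)(E_2-\Pi)\|\le4\delta$. Since $E_{W^\circ}\le E_1$ and $E_{(W^c)^\circ}\le E_2$, this proves (3).

*Entropy.* Let $m=0$ and $k=\min(|W|,|W^c|)\ge1$. By Proposition 3.1, the marginal $\widetilde\rho_W$ of $\widetilde V$ satisfies $\mathbb E\operatorname{tr}\widetilde\rho_W^2=\sum_Aq^{-c(A)}$, summed over $W$-cuts. Every such cut has weight at least $31nk$, and at most $Z^{Cj}$ cuts have weight $j$. The expectation is therefore at most $q^{-10nk}$. By a union bound, with probability at least $3/4$ we have $\operatorname{tr}\widetilde\rho_W^2\le q^{-2nk}$ for all $W$. Now use $H(\rho)\ge-\log\operatorname{tr}\rho^2$. ∎

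## 5. Lattice examples

### 5.1. Two dimensions

**Theorem 5.1 (Volume law).** *Let $D\ge2$, and let $L$ be a sufficiently large power of two. There is a pure state of qubits on $(\mathbb Z/L\mathbb Z)^D$ such that:*

- *$\mu(X,Y)\le2^{-\ell/4}$ for all regions at distance $\ell\ge C\log L$;*
- *$H(Q)\ge|Q|/100$ for every cube $Q$ of side between $C\log L$ and $L/2$.*

*Proof.* Taking a tensor product of parallel planes reduces the claim to $D=2$. Divide the torus into $r\times r$ blocks, where $r$ is a power of two between $C_1\log L$ and $2C_1\log L$. Follow a Hamiltonian cycle of adjacent blocks, and place two consecutive ring positions in each block.

Use Theorem 4.4 with $m=0$ and $r^2/2\le64nu\le r^2$, and put the unused qubits in a product state. Since $n=O(\log L)$, a large $C_1$ ensures $u\ge\max(10r,C_0\log Z)$.

Regions at distance greater than $2r$ meet only positions at ring distance at least 3 from each other. Apply (3), with $W$ the 1-neighborhood of the positions met by $X$. This gives $\mu\le2^{-r}$, and Lemma 2.1 gives the stated decay.

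A union $X$ of at most half the blocks has $H(X)\ge|X|/64$. A square of side $\ell$ differs from such a union by at most $4r\ell$ qubits, which gives the entropy bound. ∎

### 5.2. Concatenation of ring codes

A ring code needs $\Theta(\log^2N)$ qubits per position. To remove the logarithm from $\ell_0$, we use ring codes to simulate a lattice with larger sites, and then repeat. Call two vertex sets of a graph *separated* if their distance is at least 2.

**Definition 5.2 (Reading).** A *reading* of a graph $G$ by a graph $G'$, with parameters $(N,m,r)$, assigns to each $v\in G'$ a map $\gamma_v$ from the ring of $N$ positions to $G$. For every separated pair $(X,Y)$ in $G$ we require:

- **(R1)** For each $v$ there is an $m$-mixed $W$ with $\gamma_v^{-1}X\subset W^\circ$ and $\gamma_v^{-1}Y\subset(W^c)^\circ$.
- **(R2)** There is a separated pair $(X',Y')$ in $G'$ with the following property. If $v\notin X'$ and $|F|\le r$, then $\gamma_v^{-1}(X\cup F)\subset W^\circ$ for some $m$-mixed $W$ with $\varphi(W)\le0$. The same holds for $Y$ and $Y'$.

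We say that $v$ *reads* the image of $\gamma_v$. The *load* is the largest number of pairs $(v,i)$ with the same value $\gamma_v(i)$.

Suppose that $G_l$ reads $G_{l-1}$ with parameters $(N_l,m_l,r_l)$, for $1\le l\le k$. Let $G_k$ be a single vertex, for whose reading only (R1) is required. Choose a unit for each level, and let $\varepsilon_l$ be the corresponding error in Theorem 4.4.

Give each vertex $x\in G_{l-1}$ one register, the size of a ring position, for every pair $(v,i)$ with $\gamma_v(i)=x$. Encode the registers held by each $v$ with a ring code, writing position $i$ into the register $(v,i)$. This is possible if the contents of $v$ fit within the capacity in Theorem 4.4. The result is a pure state on $G_0$.

The *cone* of $v$ consists of $v$, the vertices it reads, the vertices those read, and so on. Let $\chi_l$ bound the number of level-$l$ cones that meet a given one, itself included.

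**Lemma 5.3.** *Choose positive integers $h_l\le1+r_l/\chi_{l-1}$. Put $p_0=0$ and $p_l=\varepsilon_l+(N_lp_{l-1})^{h_l}$. Every separated pair in $G_0$ satisfies*

$$\mu(X,Y)\le\sum_{l=1}^k\chi_l(\varepsilon_l+2N_lp_{l-1}).$$

The bound does not depend on the number of vertices. This is what removes size-dependent prefactors.

### 5.3. Four dimensions

Let $\Sigma(M,s)$ be the set of points of $(\mathbb Z/Ms\mathbb Z)^4$ with at least two coordinates divisible by $s$. Points at sup distance 1 are adjacent. Thus $\Sigma(L,1)$ is the full torus.

**Lemma 5.4.** *Let $s$ and $\lambda\ge16$ be powers of two, with $\lambda$ dividing $M$. There is a graph $\Sigma'$ with:*

1. *a reading of $\Sigma(M,s)$ by $\Sigma'$, with $N=2^{24}\lambda^2s$, $m=\lambda/16$, $r=\lfloor c\lambda/\log N\rfloor$ and load at most $C$;*
2. *a reading of $\Sigma'$ by $\Sigma(M/\lambda,2^{20}\lambda s)$, with $N=m=2^{17}s$, $r=0$ and load at most $Cs^3$.*

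*After the last graph is scaled by $2^{-20}$, all three lie in the same torus, on the lattice of spacing $2^{-20}$. Each vertex reads only vertices within distance $C\lambda s$.*

Lemmas 5.3 and 5.4 are proved in Appendix B. They lead to the main result.

**Theorem 5.5 (Failure of the area law).** *Let $D\ge4$, and let $L$ be a sufficiently large power of two. There is a pure state of qubits on $(\mathbb Z/L\mathbb Z)^D$ such that all regions at distance $\ell\ge C$ satisfy*

$$\operatorname{Cor}(X,Y)\le\mu(X,Y)\le2^{-\ell/C},$$

*and every cube $Q$ of side between $(\log L)^C$ and $L/2$ satisfies*

$$H(Q)\ge|Q|/(\log L)^C.$$

*Proof.* By taking tensor products we may assume $D=4$. It also suffices to use a bounded number of qubits per site, since each site can then be replaced by a block of bounded side.

*Parameters.* Let $u_0$ be a large universal power of two, and set

$$u_{t+1}=u_t^{20},\qquad s_0=1,\qquad s_{t+1}=u_t^{100}.$$

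Let $T$ be the least integer with $u_{T-1}\ge(\log L)^2$. Then $s_T\le(\log L)^{4000}$.

Starting from $\Sigma_0=\Sigma(L,1)$, apply Lemma 5.4 with $\lambda_t=2^{-20}s_{t+1}/s_t$, for $0\le t<T$. This gives graphs $\Sigma_0,\Sigma_0',\Sigma_1,\dots,\Sigma_T$. Use the unit $u_t$ for the codes of $\Sigma_t'$, and $u_t^{21}$ for those of $\Sigma_{t+1}$.

The top vertex reads $\Sigma_T$ along a closed walk around a spanning tree. Repeat each entry of the walk between two and four times, so that the length is a power of two. This length is at most $L^5$, the load is bounded, and (R1) holds with $m=0$. Use the unit $u_{T-1}$.

*Capacities.* Write $u=u_t$, so that $s_t\le u^5$ and $\lambda_t\ge u^{94}$. The two ring lengths in round $t$ are at most $u^{201}$ and $u^6$.

A vertex of $\Sigma_t$ holds $O(u\log u)$ qubits, which is a constant for $t=0$. Hence a vertex of $\Sigma_{t+1}$ holds at most $u^{21}$ qubits, and this is also true when $t+1=T$. This is within the capacity of its code. A vertex of $\Sigma_t'$ holds at most $Cs_t^3u^{21}\log u\le u^{37}$ qubits, which is below its capacity $u\lambda_t/64$.

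*Correlations.* Cone radii grow geometrically. So we may take $\chi\le Cs_t^4\le u^{21}$ for $\Sigma_t$, and $\chi\le u^{401}$ for $\Sigma_t'$ and $\Sigma_{t+1}$. The first reading has $r\ge u^{93}$, which permits $h=u$. For the second take $h=1$.

Suppose that $p(\Sigma_t)\le u^{-700}$, as holds for $t=0$. Then

$$p(\Sigma_t')\le2^{-u/10}+u^{-499u},$$

$$p(\Sigma_{t+1})\le2^{-u^{21}/10}+u^6p(\Sigma_t')\le2^{-u/20}\le u_{t+1}^{-700}.$$

The assumption therefore propagates, and each level of round $t$ contributes at most $1/u_t$ to the sum in Lemma 5.3. The top level contributes at most $3L^52^{-u_{T-1}/20}$, which tends to zero. Hence $\mu\le1/2$ for all separated pairs, and Lemma 2.1 gives exponential decay.

*Entropy.* Place all the graphs in the physical torus. Let $Q$ have side $\ell$, where $s_T^{10}\le\ell\le L/2$. Both $Q$ and its complement contain at least $(\ell/2s_T)^4$ vertices of $\Sigma_T$. By Theorem 4.4, the vertices of $\Sigma_T$ in $Q$ have at least this much entropy.

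At any level, the registers written by the vertices in $Q$ have the same entropy as those vertices. They differ from the registers located in $Q$ only within distance $Cs_T$ of $\partial Q$. A unit cube contains at most $s_T$ vertices of each level, and each holds at most $s_T$ qubits. There are $2T\le s_T$ levels to descend. Therefore

$$H(Q)\ge(\ell/2s_T)^4-C\ell^3s_T^4,$$

which gives the claim. ∎

**Remark 1.** Four dimensions enter only through Lemma 5.4. A vertex reads a two-dimensional patch, because every balanced division of such a patch has a long boundary. The patches must also move in two transverse directions, so that the simulated lattice again contains planes. The argument does not give constant $\ell_0$ in dimension two or three.

## 6. Conclusions

A finite correlation length does not imply an area law in dimension four or more. It permits entropy within a polylogarithmic factor of the volume, even when decay is measured by maximal correlation between arbitrary regions. In particular, an exact PEPS representation of the states in Theorem 5.5 needs bond dimension $\exp(L/\operatorname{polylog}L)$. In dimensions two and three, a logarithmic onset length already permits a volume law.

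Our states are not translation invariant, and we do not claim that they are ground states of gapped local Hamiltonians. The main remaining question is whether constant $\xi$ and $\ell_0$ force an area law in dimensions two and three.

## Appendix A. Proofs of auxiliary results for Theorem 4.4

### A.1. Proof of Lemma 4.1

Put $I=[a,b]$ and

$$\Phi(j)=2\sum_{1\le l\le j}t_l+\sum_{x\subset I}n_j(x).$$

Call a layer $j=(g,i)$ *proper* if $i\ge1$, $|I|\le8.2g$, and $I\supset[o-g/4,o+g/4]$ for one of its hubs $o$. A proper layer contains an arch, of weight

$$\Phi(j)+|I|+16g\le\Phi(j)+25g.$$

Let $w_*$ be the least of these weights.

*Improper layers.* If $j=(g,i)$ is improper, then some layer $j'$ of scale at most $2g$ has $\Phi(j')\le\Phi(j)-100g$. There are four cases.

- If $|I|>8.2g$, take $j'=(2g,0)$, which exists because $|I|\le0.51Z$. The gain is at least $(82-80-1.5)Bg$.
- If $|I|<3g$, then $g>8$. Take $j'=(g/2,16)$. The gain is at least $(40-33)Bg$.
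- If $3g\le|I|\le8.2g$ and $i=0$, then $I$ contains a full window of some layer $j'=(g,i')$. The gain is at least $2b_{i'}g-\frac32g\sum_{l\le i'}b_l\ge b_{i'}g/8$.
- In the remaining case, $I$ meets at most one window of layer $j$, in length at most $5g/4$. Take $j'=j-1$. The gain is at least $b_ig/4-25g$.

Iteration ends at a proper layer, and the last gain exceeds the overhead of its arch. So $w_*\le\Phi(j)-1$ for every improper $j$.

Now let $\gamma$ be a trail whose highest layer is $j$, and put $e=w(\gamma)-w_*$. A visit to a slit of scale $g'$ pays tolls $16g'$ and saves at most $8g'$. So $w(\gamma)$ is at least the reference weight of $\gamma$ plus its number of visits.

Call the first traversal of each column of $I$ *principal*. Let $h$ count the horizontal steps that are not principal or lie below layer $j$. Let $v+2$ count the vertical steps inside layer $j$ or joining it to layer $j-1$. Then

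$$w(\gamma)-\Phi(j)\ge h+v+\#\text{visits},\tag{A.1}$$

and $\gamma$ has at most $2(h+v+2)$ turns. If $j$ is improper, this proves the required bounds, with $e>0$.

*Proper layer, slit avoided.* The trail first reaches $x=o$ below layer $j$. If it visits layer $j$ both before and after that time, it pays for two more entering steps. Otherwise, all its principal steps on one side of $o$ lie below layer $j$, at an extra cost of at least $b_ig/4$. In either case $w(\gamma)-\Phi(j)\ge100g$. Hence $e\ge\frac34(w(\gamma)-\Phi(j))>0$, and (A.1) applies.

*Proper layer, slit visited.* Consider the part of $\gamma$ before it first meets the slit, and put $\alpha=o-a$. Its principal steps left of $o$ have far ends at distances $r=\alpha,\dots,1$ from $o$, in this order. Let $r_0$ index the first one that lies in layer $j$ at height at least $r$, with $r_0=0$ if there is none.

Each earlier principal step costs at least $n_j(x)+2$. Let $h'$ count the other horizontal steps of this part, apart from these $\alpha$ principal ones. Let $v'$ count its vertical steps beyond a direct ascent to height $r_0$. This part exceeds the weight of the half-arch by at least

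$$(\alpha-r_0)+h'+v'+\#\text{visits to other slits}.$$

It has at most $2(\alpha-r_0+h'+v')+2$ turns, and its surplus vanishes only if it is the half-arch.

The same argument applies in reverse after the last visit to the slit. In the middle part, every step off the slit contributes to the excess, directly or through a toll. Adding the three parts completes the proof. ∎

### A.2. Proof of Lemma 4.2

The boundaries of $W$-cuts are exactly the sets of steps whose odd nodes are the endpoints of $W$ in row $0$. Any such set decomposes into open and closed trails. If its weight is at most $0.505nZ$, then Lemma 4.1 applies to every open trail. We may delete closed trails and replace open ones by lightest arches, adding steps modulo 2. The result still bounds a $W$-cut.

*The minimal cut.* Cutting along row $0$ shows that $c(S_0)\le nZ/2$. By minimality, every trail decomposition of $\partial S_0$ consists of arches.

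If two arches shared a node, every pairing of the four pieces there would again give arches. Away from slits this is impossible, since an arch never joins a horizontal step to the step above the node. On a slit, two of the pieces would come from the same side, which is also impossible.

So the arches are disjoint. Their vertical parts lie at multiples of 32, and their horizontal parts have heights congruent to 4 modulo 8. Ribbons of different half-arches therefore neither overlap nor share a bond of positive weight.

*Splitting the excess.* Put $R_1=R\cap S_0$, $R_2=R\setminus S_0$ and $S_1=S_0\cup R_2$. By (3.1),

$$e(R)=e(R_1)+[c(S_1)-c(S_0)]+2w\big(R_2,\,S_0\setminus(S\cup R)\big).\tag{A.2}$$

The set $R_1$ consists of runs of squares in ribbons. For a square other than the corner of its ribbon, the two sides parallel to the ribbon have equal weight. So a run contributes the weights of its two end steps, plus $\pm(n_j(x)+1)$ if it contains the corner, in column $x$.

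The minus sign occurs only for the ribbon outside the bend. In that case the lower end step weighs at least $n_j(x)+2$. Every run therefore contributes at least 1, and $\kappa(R_1)\le Ce(R_1)$.

Call a half-arch, and its arch, *disturbed* if a step of the half-arch borders $R_2$. The square on the other side of that step either belongs to $R_1$ or contributes to the last term of (A.2). So at most $e(R)$ half-arches are disturbed. If none is disturbed, then $c(S_1)-c(S_0)=c(R_2)$. In all cases $e(R)\ge1$.

*Counting corners.* If $c(S_1)>0.505nZ$, then

$$\kappa(R_2)\le2\big(c(S_0)+c(S_1)\big)\le Ce(R).$$

Otherwise, let $J_0$ be the union of the disturbed arches, and let $J$ be the sum modulo 2 of $\partial S_1$ and the undisturbed arches. Then

$$\partial R_2=J\mathbin\triangle J_0,\qquad w(J)-w(J_0)=c(S_1)-c(S_0).$$

Decompose $J$ into trails that turn at every node of degree four. At most $e(R)$ of them are open. Since $J_0$ is lightest for its set of odd nodes, the excesses of the open trails and the weights of the closed ones sum to at most $e(R)$.

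By Lemma 4.1, $J$ and $J_0$ have $O(e(R))$ endpoints, turns, and horizontal steps meeting slits or the line $x=0$. These account for every node counted by $\kappa(R_2)$. Indeed, a straight crossing of $J$ and $J_0$ away from slits cannot occur, because $R_2$ lies on only one side of $J_0$. Similarly, disjointness of $R_1$ and $R_2$ gives $\kappa(R)\le\kappa(R_1)+\kappa(R_2)$.

*The cap.* Suppose that $R$ contains the cap. We may assume $e(R)\le\theta nZ$, since otherwise $e(R)\ge m$.

Every column of $W$ contains a horizontal step of $\partial S_0$, and every column of $W^c$ contains one of $\partial S_1$. These steps weigh at least $(1-\theta)n$. Since $c(S_0)\le nZ/2$ and $c(S_1)\le(1/2+\theta)nZ$, the density of $W$ lies in $[0.4,0.6]$. For the same reason, at most $3\theta Z$ columns contain steps of both boundaries. Discard those columns.

A remaining column of $W$ lies under a disturbed half-arch. A remaining column of $W^c$ lies under no half-arch. Each of the $m$ arcs therefore contains, in its interior, an end of the horizontal projection of a disturbed half-arch. Hence $m\le2e(R)$. ∎

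### A.3. Proof of Lemma 4.3

Apply Proposition 3.1. Extend $\pi$ by the identity to the terminals, the deleted faces and $S$. Put $f(v)=d(\pi_v,\mathrm{id})$ and $R_s=\{f\ge s\}$. The *defect* of a bond $vv'$ is

$$d(\pi_v,\pi_{v'})-|f(v)-f(v')|\ge0.$$

Let $\mathcal E$ be $\sum_{s\ge1}e(R_s)$ plus the total defect of the bonds of positive weight.

An input bond of weight $w$ at $v$ contributes at least $-wf(v)$ to $E(\pi)$. The logical input has weight at most $m/4$, which is at most $e(R_s)/2$ whenever $R_s$ contains the cap. Summing over levels gives $E(\pi)\ge\mathcal E/2$.

For a slice, normalized by $q^{1/8}$, one output weight decreases by $1/4$. This lowers $E(\pi)$ by $f(v)/4\le\mathcal E/4$. So $E(\pi)\ge\mathcal E/4$ in both cases.

To count assignments, attach to each horizontal step the increment $\sigma=\pi_{\rm below}^{-1}\pi_{\rm above}$. The increments determine $\pi$. By bi-invariance of $d$, the distance between the two increments at a node is at most the sum of the distances across its horizontal steps. It is also at most the corresponding sum across its vertical steps.

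The sets $R_s$ are nested. So their boundaries cannot include both a straight horizontal passage and a straight vertical passage through the same node. Away from slits, use the bound for a direction with no straight passage. On slits use the horizontal bound. In each row also record one increment next to $x=0$.

These data describe $\pi$ by at most

$$C\sum_s\kappa(R_s)+C\cdot(\text{total defect})\le C\mathcal E$$

transpositions, each with a location in the grid. Thus at most $(Zp)^{Ck}$ assignments have $\mathcal E=k$, and exactly one has $\mathcal E=0$.

For large $C_0$ it follows that $\sum_\pi q^{-E(\pi)}\le2$. Therefore

$$\mathbb E\|M\|^{2p}\le2^{p+1},\qquad\mathbb E\|M_j\|^{2p}\le2^{p+1}q^{-p/4}.$$

Summing the second bound over the $q^{1/4}\le2^p$ slices proves the lemma. ∎

## Appendix B. Proofs of auxiliary results for Theorem 5.5

### B.1. Proof of Lemma 5.3

Repeated use of (R2) gives separated pairs $(X_l,Y_l)$ for $l<k$, starting from $(X,Y)$.

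Fix a vertex $v$ of level $l$. Let $\Pi_v$ project onto its code. Let $E_v^X,E_v^Y$ be the projections of Section 2.2 for the registers it writes in $X_{l-1}$ and $Y_{l-1}$. By (R1),

$$\|(E_v^X-\Pi_v)(E_v^Y-\Pi_v)\|\le\varepsilon_l.\tag{B.1}$$

Let $T_v$ be the composition of the codes of levels $1,\dots,l-1$ in the cone of $v$. Registers in the cone that are written by vertices outside it count as additional inputs. Put $\mathcal K_v=T_v\operatorname{Ran}\Pi_v$, and let $\mathcal X_v$ be the span of $\mathcal A_X\mathcal K_v$. We first show that

$$\|(1-E_v^X)T_v^*\xi\|\le\delta\|\xi\|\quad(\xi\in\mathcal X_v),\qquad\delta=N_lp_{l-1}.\tag{B.2}$$

*Leakage within a cone.* Let $\Gamma(A)=T_v^*AT_v$ on $\mathcal A_X$. Let $f$ be a set of *flagged* vertices of levels $1,\dots,l-1$ in the cone. Call a vertex of level $j\ge1$ *bad* if it is flagged or reads more than $r_j$ bad vertices.

Define $\Gamma^f$ by ascending through the levels. Suppose a vertex $x\notin X_j$ reads at most $r_j$ bad vertices. Replace its map by $\Gamma_x^1$ if it is flagged, and by $\Gamma_x^0$ otherwise. Every other vertex keeps its map if unflagged and contributes zero if flagged.

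By induction, at level $j$ the resulting operators act only on $X_j$ and on bad vertices. Hence (R2) and Theorem 4.4 supply each decomposition that is used. We have $\sum_f\Gamma^f=\Gamma$. Summing over flags from the top level downwards gives, for every set $F$,

$$\sum_{f\supset F}\Gamma^f\preceq\varepsilon(F)\,\Gamma,\qquad\varepsilon(F)=\prod_{x\in F}\varepsilon_{\mathrm{level}(x)}.$$

A bad vertex of level $j$ is either flagged or reads $h_j$ bad vertices with disjoint cones. By induction, it has a fixed family of witness sets $F$ in its cone, with $\sum_F\varepsilon(F)\le p_j$, one of which is entirely flagged whenever it is bad. Let $\Gamma^{\rm bad}$ be the sum of those $\Gamma^f$ for which $v$ reads a bad vertex. Then $\Gamma^{\rm bad}\preceq\delta\Gamma$.

The values of the other $\Gamma^f$ map $\operatorname{Ran}\Pi_v$ into $\operatorname{Ran}E_v^X$. Write $\xi=\sum_iA_iT_v\zeta_i$ with $\zeta_i\in\operatorname{Ran}\Pi_v$, and let $E_v^X\eta=0$. Cauchy–Schwarz for the completely positive map $\Gamma^{\rm bad}$ gives

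$$|\langle\eta,T_v^*\xi\rangle|^2\le\langle\eta,\Gamma^{\rm bad}(1)\eta\rangle\sum_{i,j}\langle\zeta_i,\Gamma^{\rm bad}(A_i^*A_j)\zeta_j\rangle\le\delta^2\|\eta\|^2\|\xi\|^2.$$

This proves (B.2). The same bound holds for $Y$.

*Combining cones.* Let $P_l$ project onto the range of the complete encoding from level $l$ to level $0$. Then $P_0=1$ and $P_k=\psi\psi^*$. For $A\in\mathcal A_X$ and $B\in\mathcal A_Y$, we bound each term $\langle B\psi,(P_{l-1}-P_l)A\psi\rangle$.

Color level $l$ with $\chi_l$ colors so that vertices of the same color have disjoint cones. Telescope $1-\prod_v\Pi_v$ over the colors. This writes $P_{l-1}-P_l$ as a sum of $\chi_l$ terms of the form

$$T\,O\Big(1-\prod_v\Pi_v\Big)T^*.$$

Here $v$ runs over one color class and $T=\bigotimes_vT_v\otimes1$. The projection $O$ collects the earlier colors and the rest of the encoding. It acts trivially on the registers written by this class.

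Decompose $\mathcal X_v=\mathcal K_v\oplus\mathcal X_v'$. The map $T_v^*$ sends $\mathcal K_v$ into $\operatorname{Ran}\Pi_v$ and $\mathcal X_v'$ into $\ker\Pi_v$. The vector $A\psi$ lies in $\bigotimes_v\mathcal X_v$, tensored with the remaining sites. It is therefore an orthogonal sum $\sum_F\xi_F$, where $F$ lists the primed factors. Write $B\psi=\sum_F\eta_F$ in the same way.

Only equal, nonempty sets $F$ contribute to the inner product. For each $v\in F$, insert $E_v^X+(1-E_v^X)$. In the first term also insert $E_v^Y+(1-E_v^Y)$. By (B.1) and (B.2), the contribution of $F$ is at most

$$(\varepsilon_l+2\delta)^{|F|}\|\xi_F\|\|\eta_F\|.$$

We may assume $\varepsilon_l+2\delta\le1$, since otherwise the lemma is trivial. Each color then contributes at most $(\varepsilon_l+2\delta)\|A\psi\|\|B\psi\|$. Sum over colors and levels. ∎

### B.2. Proof of Lemma 5.4

Work in the real torus of side $Ms$, and put $K=2^{10}$. Let $\Sigma'$ consist of the points of $K^{-1}\mathbb Z^4$ with at least three coordinates in $s\mathbb Z$ and at least two in $\lambda s\mathbb Z$. Points at distance $1/K$ are adjacent. Thus $\Sigma'$ draws a grid of $s\times s$ squares on each plane of the final graph. The first reading builds this grid, and the second fills its squares.

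*The first reading.* Let $a=(1,1,1,5)$ and $b=(1,2,3,2)$. Both vectors have $\ell^1$ norm 8, and all their $2\times2$ minors are nonzero. Put $y_{\alpha\beta}=s(\alpha a+\beta b)$ for $0\le\alpha,\beta<\lambda$. Fix paths of eight coordinate edges of length $s$ from $0$ to $sa$ and to $sb$. The *loop* at $y_{\alpha\beta}$ runs out and back along the translates of both paths.

List the index square by horizontal lines in snake order, continue by vertical lines in snake order, and then retrace the list. For each of these $4\lambda^2$ entries, traverse its loop 127 times. Then move to the next entry along one of the fixed paths at quarter speed. If the next entry is the same, traverse the loop once more instead. Sample each edge at $Ks$ equally spaced times, or at $4Ks$ times at quarter speed. This gives a closed curve with $N=2^{24}\lambda^2s$ samples.

Write $z\in\Sigma'$ as $z_0+te_d$, with $z_0\in s\mathbb Z^4$ and $0\le t<s$. Translate the curve by $z$. Replace each edge parallel to $e_d$ by the three-segment detour through its translate by $\min(t,s-t)e_{d+1}$, with indices modulo 4. Traverse each detour at constant speed.

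Call the resulting samples $\widetilde\gamma_z(i)$. They have at least two coordinates in $s\mathbb Z$, so $\gamma_z(i)=\lfloor\widetilde\gamma_z(i)\rfloor$ lies in $\Sigma(M,s)$. Changing $i$ or $z$ to a neighbor moves a sample by less than $1/10$.

*Load.* Fix the value $\gamma_z(i)$, the direction $d$, and two coordinates in which $z$ is divisible by $\lambda s$. Because the minors are nonzero, $O(1)$ pairs $(\alpha,\beta)$ are possible. Hence there are $O(1)$ possible edge traversals and points $z_0$.

On a segment transverse to $e_d$, coordinate $d$ leaves $O(1)$ choices of $t$. On the middle segment of a detour, coordinate $d+1$ does the same. There are then $O(1)$ choices of $i$.

*Mixing.* We claim that every set $W=\widetilde\gamma_z^{-1}(U)$ is $\lambda/16$-mixed. Suppose its density lies in $[0.4,0.6]$. Let $U_1$ be the set of index pairs whose loop has at least a tenth of its samples in $W$, and define $U_0$ likewise for $W^c$. These sets cover the index square, and each has density at least $0.29$.

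Discard at most $3\theta Z$ columns. Call a pair *lost* if, at one of its four entries, at least a tenth of the columns of the 127 loops are discarded. Lost pairs have density at most $0.013$. Remove them from $U_0$ and $U_1$.

Suppose fewer than $\lambda/10$ lines in each direction meet both sets. Then at least $0.17\lambda$ horizontal lines miss $U_0$, and at least $0.17\lambda$ vertical lines miss $U_1$. All their intersections are lost, which contradicts $0.17^2>0.013$. So at least $\lambda/10$ parallel lines meet both sets, and these supply the required arcs.

*Conditions (R1) and (R2).* Let $\widehat X$ be the preimage of $X$ under the floor map. Separated sets satisfy $\operatorname{dist}(\widehat X,\widehat Y)\ge1$. Define

$$W_j(z,X)=\{i:\operatorname{dist}(\widetilde\gamma_z(i),\widehat X)\le j/10\}.$$

These sets are mixed, and $W_j\subset W_{j+1}^\circ$. Condition (R1) holds with $W_1(z,X)$.

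Let $X'=\{z:\varphi(W_2(z,X))>0\}$, and define $Y'$ likewise. If $z$ and $z'$ are equal or adjacent, then $W_2(z,X)$ and $W_2(z',Y)$ are disjoint. So $\varphi$ cannot be positive on both, and $(X',Y')$ is separated.

If $z\notin X'$, Theorem 4.4(1) gives $\varphi(W_1(z,X))\le-m/2$. By the load bound, replacing $X$ by $X\cup F$ adds $O(|F|)$ positions to $W_1$. This raises $\varphi$ by $O(n|F|)$, so (R2) holds with $r=\lfloor c\lambda/\log N\rfloor$.

*The second reading.* The rescaled final graph has spacing $K^{-2}$. For each of its vertices $x$, choose a closed grid square $Q$ containing it. For three different sides of $Q$, let $\rho_1,\rho_2,\rho_3$ be retractions of $Q$ onto its boundary with that open side removed. Radial projection from the point at distance $s$ outside the midpoint of the side has Lipschitz constant at most 20. Every boundary point is fixed by at least two of these maps. Let $x_j\in\Sigma'$ be $\rho_j(x)$ rounded down coordinatewise to a multiple of $1/K$.

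The map $\gamma_x$ goes once around $\partial Q$, listing each vertex twice. For each $j$, insert $40Ks$ further copies of $x_j$ between its two copies. Then $N=128Ks$, and the load is $O(s^3)$.

Let $X'$ be the set of $x$ for which at least two of $x_1,x_2,x_3$ lie in $X$, and define $Y'$ likewise. Let $W$ be the 1-neighborhood of $\gamma_x^{-1}X$ in the ring. Its density is at least $5/8$ if $x\in X'$, and at most $3/8$ otherwise. It is therefore $N$-mixed, and it serves for (R1). When $x\notin X'$, it also serves for (R2) with $r=0$.

It remains to show that $(X',Y')$ is separated. Suppose that $x\in X'$ and $x'\in Y'$ are equal or adjacent. If they use the same square, the two majorities share an index $j$. Then $x_j\in X$ and $x_j'\in Y$ are equal or adjacent, a contradiction.

If they use different squares, each lies within $K^{-2}$ of the boundary of its own square. Two of its retractions then move it by at most $21K^{-2}$, and one of these belongs to its majority. We obtain two points within $43K^{-2}<1/K$ of each other that round into $X$ and $Y$. This again contradicts separation. ∎

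## References

1. D. Aharonov and M. Ben-Or, *Fault-tolerant quantum computation with constant error rate*, SIAM J. Comput. 38 (2008).
2. I. Arad, A. Kitaev, Z. Landau and U. Vazirani, *An area law and sub-exponential algorithm for 1D systems*, arXiv:1301.1162.
3. S. Beigi, *A new quantum data processing inequality*, J. Math. Phys. 54 (2013).
4. F. G. S. L. Brandão and M. Horodecki, *An area law for entanglement from exponential decay of correlations*, Nature Phys. 9 (2013).
5. F. G. S. L. Brandão and M. Horodecki, *Exponential decay of correlations implies area law*, Comm. Math. Phys. 333 (2015).
6. N. Cheng, C. Lancien, G. Penington, M. Walter and F. Witteveen, *Random tensor networks with nontrivial links*, arXiv:2206.10482.
7. J. Cho, *Realistic area-law bound on entanglement from exponentially decaying correlations*, Phys. Rev. X 8 (2018).
8. M. B. Hastings, *An area law for one-dimensional quantum systems*, J. Stat. Mech. (2007), P08024.
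9. M. B. Hastings, *Random unitaries give quantum expanders*, Phys. Rev. A 76 (2007).
10. M. B. Hastings, *Random MERA states and the tightness of the Brandao–Horodecki entropy bound*, arXiv:1505.06468.
11. M. B. Hastings and T. Koma, *Spectral gap and exponential decay of correlations*, Comm. Math. Phys. 265 (2006).
12. P. Hayden, D. Leung, P. W. Shor and A. Winter, *Randomizing quantum states: constructions and applications*, Comm. Math. Phys. 250 (2004).
13. P. Hayden, S. Nezami, X.-L. Qi, N. Thomas, M. Walter and Z. Yang, *Holographic duality from random tensor networks*, arXiv:1601.01694.
14. T. Kuwahara, *The Rényi area law conjecture is false below $\alpha=1$ in high dimensions*, arXiv:2610.15199.
15. F. Lust-Piquard and G. Pisier, *Non commutative Khintchine and Paley inequalities*, Ark. Mat. 29 (1991).
16. T. Mori and B. Yoshida, *Does connected wedge imply distillable entanglement?*, arXiv:2411.03426.
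17. OpenAI, *A two-dimensional area law from a global spectral gap*, preprint, September 2026, github.com/openai/math.
18. G. Pisier, *Quantum expanders and geometry of operator spaces*, J. Eur. Math. Soc. 16 (2014).
19. M. Rudelson, *Random vectors in the isotropic position*, J. Funct. Anal. 164 (1999).
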